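\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Map}{\operatorname{Map}_*}
\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\sm}{\wedge}
\newcommand{\sss}[1]{\bigskip\noindent(#1)\ }
\newcommand{\Pf}{\smallskip{\it Proof.}\quad}

\begin{document}

\title{\bf Unstable nilpotence and the category of smash powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a map from a finite complex to a connected space. We show that the Lusternik--Schnirelmann category of every sufficiently high smash power of $f$ equals the cup length of $f$ in the Morava $K$-theories. In cup length zero this is the nilpotence theorem with no suspensions. In cup length one it determines the finite complexes some smash power of which is a suspension. The proof rests on an analogue of the Freudenthal theorem, in which the circle is replaced by an arbitrary connected finite complex.
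\end{abstract}

\renewcommand{\thefootnote}{}
\footnotetext{2020 {\it Mathematics Subject Classification.} Primary 55M30; Secondary 55P42, 55P65.

Key words: nilpotence theorem, Lusternik--Schnirelmann category, calculus of functors.}

This paper gives a form of the nilpotence theorem for spaces, and uses it to compute the Lusternik--Schnirelmann category of high smash powers.

By the theorem of E. Devinatz, M. Hopkins and J. Smith, a map out of a finite spectrum has a null smash power if and only if it is zero in all Morava $K$-theories (see [DHS] and [HS]). For a map of spaces $f: X\to Y$ this tells when some $f^{\sm n}$ becomes null after suspension. One may ask whether the suspensions are needed. More generally, the failure of a map to be null is measured by its category: $\cat(f)$ is the least $\ell$ such that $X$ has a cover by $\ell+1$ open sets, on each of which $f$ is null-homotopic. The numbers $\cat(f^{\sm n})$ do not increase with $n$, and our problem is to find their eventual value.

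There is a classical lower bound. Let $\delta_r: Y\to Y^{\sm r}$ be the reduced diagonal. Let $\ell(f)$ be the largest $r$ such that $\delta_r f$ is non-zero in some Morava $K$-theory, or $0$ if there is no such $r$. Here all primes are allowed, and rational and mod $p$ homology are included. When $Y$ is finite, $\ell(f)$ is the greatest length of a non-zero product of reduced cohomology classes pulled back from $Y$. We write $\ell(X)$ for $\ell(\id_X)$. One has $\ell(f)\le\cat(f^{\sm n})$ for all $n$.

For a fixed $n$ the inequality is often strict. The obstructions include Massey products and the Hopf invariants of I. Berstein and P. Hilton [BH], and some of them are unstable, as in the examples of N. Iwase [Iw]. So the stable theorem does not apply to them directly. Nor do the smash powers approach the stable range, since their dimension and connectivity both grow linearly. Nevertheless all these obstructions disappear. Denote by $P_m$ the $m$-th Taylor approximation of the identity functor of pointed spaces, in the sense of T. Goodwillie; thus $P_1=\Omega^\infty\Sigma^\infty$. We prove the following (see (2.2), (2.3), (2.5) and (3.1)).
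\bigskip

{\bf Main Theorem.}\quad{\it Let $X$ be a finite pointed complex.

(I) For any pointed map $f$ from $X$ to a connected CW complex,
$$\cat(f^{\sm n})=\ell(f)\qquad\mbox{for all sufficiently large } n.$$
In particular, some smash power of $f$ is null-homotopic, as a map of spaces, if and only if $f$ is zero in every Morava $K$-theory.

(II) Assume $X$ connected. Some smash power of $X$ is homotopy equivalent to a suspension if and only if all products of reduced classes vanish in every Morava $K$-theory of $X$.

(III) Assume $X$ connected, and let $m\ge1$. The map
$$\colim_n\,[A\sm X^{\sm n},\,B\sm X^{\sm n}]\to\colim_n\,[A\sm X^{\sm n},\,P_m(B\sm X^{\sm n})]$$
is bijective for all finite complexes $A$, $B$ if and only if $m\ge\ell(X)$.}
\bigskip

Ordinary cohomology does not suffice in these statements; by (3.3), the theory $K(h)$ is needed for every prime and every height $h\ge 1$.

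The closest earlier use of the nilpotence theorem is in the work of Hopkins [Ho] and V. Rao [Ra] on iterated commutators in finite $H$-spaces. For relations between the Taylor tower and invariants of Lusternik--Schnirelmann type, see R. Eldred [El]. When $X=S^1$, part (III) with $m=1$ follows from the Freudenthal theorem. In that case the mechanism of our Proposition (1.2), the lowering of the skeletal filtration of an extended power by suspension, is familiar from the EHP sequence (see [Be]).

Our problem is suggested by [DHS], but we have not seen it recorded as a conjecture. The case $\ell(f)=0$ of (I) also has a short proof from the nilpotence and Freudenthal theorems, given in (2.4), and it may be known to specialists. That argument does not treat $\ell(f)\ge1$, where the main content of the paper lies.

We recall in \S0 the theorems we use. In \S1 we prove a lifting theorem for natural transformations. It is applied to the fat wedge in \S2, and to the identity functor in \S3. Two finiteness properties make the proof work. Each obstruction lies over a finite skeleton of the classifying space of a symmetric group, so finitely many smash factors kill it. And the number of obstructions is bounded in terms of $\dim X$, independently of the number of smash factors already used.

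\setcounter{section}{-1}
\section{Basic notions.}

Spaces are pointed and have the homotopy type of CW complexes, and $[A,Z]$ is the set of pointed homotopy classes. Fibers and fiber products are taken in the homotopy sense. Homology and cohomology are reduced. If $Y$ is connected and $B$ is any space, then $B\sm Y^{\sm n}$ is $(n-1)$-connected.

\sss{0.1}{\it Cup length.}\quad
By a {\it Morava $K$-theory} we mean one of the theories $H\mathbb Q$, $H\mathbb F_p$, or $K(h)$ at $p$, where $p$ is a prime and $1\le h<\infty$. The coefficients of such a theory $K$ form a graded field. So the K\"unneth formula holds, and $K^*(Z)$ is dual to $K_*(Z)$.

Let $f:X\to Y$ be a map with $X$ finite and $Y$ connected. Since $\delta_{r+1}$ factors through $\delta_r$, the number $\ell(f)$ is characterized by
$$r>\ell(f)\iff K_*(\delta_rf)=0\ \mbox{ for every Morava $K$-theory }K.$$
It is at most $\dim X$, because $Y^{\sm r}$ is $(r-1)$-connected. Up to a permutation of factors one has
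$$\delta_r\circ f^{\sm n}=(\delta_rf)^{\sm n}.\eqno{(0.1.a)}$$
The K\"unneth formula therefore gives $\ell(f^{\sm n})=\ell(f)$.

\sss{0.2}{\it Category.}\quad
The {\it fat wedge} $W_\ell(Y)\subset Y^{\ell+1}$ consists of the tuples with at least one coordinate at the base point. In particular $W_0(Y)$ is a point. Let $\Delta:Y\to Y^{\ell+1}$ be the diagonal. Then $\cat(f)\le\ell$ if and only if $\Delta f$ can be deformed into $W_\ell(Y)$, see [BG]. In that case $\delta_{\ell+1}f$ is null-homotopic. Hence
$$\ell(f)\le\cat(f^{\sm n})\qquad\mbox{for all } n\ge1.\eqno{(0.2.a)}$$
One writes $\cat(X)$ for $\cat(\id_X)$. A simply connected complex has category at most one if and only if it is a co-$H$-space.

\sss{0.3}{\it The stable nilpotence theorem.}\quad
By [HS], Theorem 3, a map from a finite spectrum to a $p$-local spectrum has a null smash power if it is zero in $H\mathbb Q$, in $H\mathbb F_p$, and in $K(h)$ at $p$ for all $h$.

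The integral version follows. If a map $u$ out of a finite spectrum is zero in every Morava $K$-theory, then it has finite order, say $e$. For large $N$ the map $u^{\sm N}$ is null after localization at each prime dividing $e$. As it is also killed by $e$, it is null.

\bigskip
(0.3.1) {\bf Lemma.}\quad{\it Let $f:X\to Y$ be a map from a finite complex to a connected CW complex. There are a finite connected subcomplex $Y_0$ containing $f(X)$, and an integer $N\ge1$, such that the map
$$g=f^{\sm N}:X^{\sm N}\to Y_0^{\sm N}$$
has $\delta_rg$ stably null for all $r>\ell(f)$. If $Y$ is finite one may take $Y_0=Y$.}

\Pf Put $\ell=\ell(f)$. Choose $N$ such that $(\delta_{\ell+1}f)^{\sm N}$ is stably null. Its source is finite, and its target is the filtered union of the complexes $Y_0^{\sm(\ell+1)N}$. So it is stably null as a map to one of these. By (0.1.a) this is the assertion for $r=\ell+1$, and the cases $r>\ell+1$ follow.

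\sss{0.4}{\it Taylor approximations.}\quad
A {\it functor} will mean a homotopy functor $F$ from pointed spaces to pointed spaces with $F(*)\simeq *$. We regard it as a functor of $\infty$-categories, so that it acts on mapping spaces. Recall that $F$ is {\it $r$-excisive} if it takes strongly cocartesian $(r+1)$-cubes to cartesian cubes. We need three results of [Go-2].
\smallskip

(a) There is a universal map $F\to P_rF$ to an $r$-excisive functor. The $P_rF$ form a tower with $P_0F\simeq*$, and $P_r$ commutes with fiber products ([Go-2], \S1). An $r$-excisive functor $L$ with $P_{r-1}L\simeq *$ is called {\it $r$-homogeneous}. The fiber of a map of $r$-homogeneous functors is again $r$-homogeneous.

(b) For $r\ge1$ there is a fiber sequence
$$P_rF\to P_{r-1}F\to R_rF,$$
natural in $F$, in which $R_rF$ is $r$-homogeneous ([Go-2], Lemma 2.2; see also [Lu], \S6.1.2).

(c) The restriction of an $r$-homogeneous functor to finite complexes has the form
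$$Z\mapsto\Omega^\infty\bigl((C\sm Z^{\sm r})_{h\Sigma_r}\bigr),$$
where $C$ is a spectrum with an action of the symmetric group $\Sigma_r$ ([Go-2], \S\S2, 3 and 5).

\sss{0.5}{\it Connectivity estimates.}\quad
A functor $F$ is {\it stably $r$-excisive} if there are constants $q$, $\kappa$ with the following property. Whenever $\mathcal Z$ is a strongly cocartesian $(r+1)$-cube whose initial maps $\mathcal Z(\emptyset)\to\mathcal Z(\{s\})$ are $k_s$-connected with $k_s\ge\kappa$, the cube $F\mathcal Z$ is $(\sum k_s-q)$-cartesian.

A map $F\to G$ is an {\it agreement to order $r$} if there is a constant $q$ such that, for all large $k$ and all $(k-1)$-connected $Z$, the map $F(Z)\to G(Z)$ is $((r+1)k-q)$-connected. By [Go-2], Propositions 1.5 and 1.6, we have:
\smallskip

(a) If $F$ is stably $r$-excisive, then $F\to P_rF$ is an agreement to order $r$.

(b) An agreement to order $r$ induces an equivalence $P_rF\to P_rG$.
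\smallskip

We call $F$ {\it admissible} if it is stably $r$-excisive for all sufficiently large $r$. An $m$-excisive functor is admissible, being $r$-excisive for all $r\ge m$. A fiber product of admissible functors is admissible, since a fiber product of $k$-cartesian cubes is $(k-1)$-cartesian.

To verify admissibility we use the following theorem ([Go-1], Theorem 2.5).
\smallskip

(c) Let $\mathcal Y$ be a cube of spaces indexed by the subsets of a finite set $S$. Assume that for each non-empty $T\subset S$ the face indexed by the subsets of $T$ is $k(T)$-cocartesian, and that $k(T')\le k(T)$ for $T'\subset T$. Then $\mathcal Y$ is $k$-cartesian, where $k$ is the minimum of $1-|S|+\sum_i k(T_i)$ over all partitions $\{T_i\}$ of $S$ into non-empty subsets.

\section{The lifting theorem.}

In this section $A$, $B$, $X$ and $Y$ are finite complexes, and $Y$ is connected.

\sss{1.1}{\it Multiplication by a map.}\quad
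For a functor $F$, the {\it assembly map} $F(B)\sm Y\to F(B\sm Y)$ is the adjoint of the composite
$$Y\to\Map(B,B\sm Y)\to\Map(F(B),F(B\sm Y)).$$
Given $\alpha\in[A,F(B)]$ and $g:X\to Y$, let $\alpha\cdot g$ be the class of
$$A\sm X\xrightarrow{\ \alpha\sm g\ }F(B)\sm Y\longrightarrow F(B\sm Y).$$
It depends only on the restriction of $F$ to finite complexes. The following properties are immediate from the definition.
\smallskip

(i) If $\eta:F\to G$ is a map of functors, then $\eta(\alpha\cdot g)=(\eta\alpha)\cdot g$.

(ii) One has $(\alpha\cdot g)\cdot g'=\alpha\cdot(g\sm g')$. If $\alpha$ is null, so is $\alpha\cdot g$.

(iii) Let $F(Z)=\Omega^\infty(D\sm Z^{\sm r})$ for a spectrum $D$. Then $\alpha\cdot g$ is the stable map
$$\alpha\sm(\delta_rg):A\sm X\to D\sm B^{\sm r}\sm Y^{\sm r}\cong D\sm(B\sm Y)^{\sm r}.$$
Indeed $F$ takes the map $b\mapsto b\sm y$ to the map inserting $y$ in each of the $r$ factors.
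\smallskip

We write $\alpha\cdot g^n$ for $\alpha\cdot g^{\sm n}$, and set
$$F_g(A,B)=\colim_n\,[A\sm X^{\sm n},\,F(B\sm Y^{\sm n})],$$
the transition maps being multiplication by $g$. This set is functorial in $F$. It does not change when $g$ is replaced by a smash power.

\sss{1.2}{\bf Proposition.}\quad{\it Let $L$ be an $r$-homogeneous functor, $r\ge1$, and let $g:X\to Y$ be a map with $\delta_rg$ stably null. Then for each $\alpha\in[A,L(B)]$, the class $\alpha\cdot g^n$ is null for large $n$.}

\Pf By (0.4),(c), on finite complexes we have $L=\Omega^\infty E$ with
$$E(Z)=(C\sm Z^{\sm r})\sm_{\Sigma_r}(E\Sigma_r)_+\,.$$
Take for $E\Sigma_r$ a free $\Sigma_r$-complex with finitely many cells in each dimension. Let $E^j$ be the functor obtained by replacing $E\Sigma_r$ with its $j$-skeleton; thus $E^{-1}=*$. There are natural cofiber sequences of spectra
$$E^{j-1}(Z)\to E^j(Z)\to D_j\sm Z^{\sm r},\eqno{(1.2.a)}$$
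where $D_j$ is a wedge of copies of $\Sigma^jC$, one for each orbit of $j$-cells.

Since $A$ is finite, $\alpha$ comes from a class $\alpha_j\in[A,\Omega^\infty E^j(B)]$ for some $j$. By (1.1),(i) and (iii), the image of $\alpha_j\cdot g$ in the third term of (1.2.a) is a smash product with one factor $\delta_rg$. So this image is null, and $\alpha_j\cdot g$ comes from a class
$$\alpha_{j-1}\in[A\sm X,\,\Omega^\infty E^{j-1}(B\sm Y)].$$
The same argument applies to $\alpha_{j-1}$. After $j+1$ steps we find that $\alpha\cdot g^{j+1}$ comes from $E^{-1}$, and is therefore null.

\bigskip
{\it Remark.}\quad The null-homotopy of $\delta_rg$ is not assumed to be $\Sigma_r$-equivariant. This is why the exponent depends on $\alpha$.

\sss{1.3}{\it The tower of a map of functors.}\quad
Let $\eta:F\to G$ be a map of functors. For $r\ge0$ set
$$F^{(r)}=G\times_{P_rG}P_rF.$$
These form a tower of functors under $F$ and over $G$.

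\bigskip
(1.3.1) {\bf Lemma.}\quad{\it (1) For $r\ge1$ there is a fiber sequence of functors
$$F^{(r)}\to F^{(r-1)}\xrightarrow{\ o_r\ }L_r$$
with $L_r$ an $r$-homogeneous functor.

(2) If $F$ and $G$ are stably $r$-excisive, then $F\to F^{(r)}$ is an agreement to order $r$.}

\Pf (1) Let $L_r$ be the fiber of $R_rF\to R_rG$; it is $r$-homogeneous. By (0.4),(b) for $G$, we have
$$M:=P_rG\times_{P_{r-1}G}P_{r-1}F\ \simeq\ *\times_{R_rG}P_{r-1}F.$$
So $P_{r-1}F\to R_rF$ induces a map $M\to *\times_{R_rG}R_rF=L_r$. Its fiber is $*\times_{R_rF}P_{r-1}F$, namely $P_rF$. Now $F^{(r-1)}\simeq G\times_{P_rG}M$. We let $o_r$ be the composite $F^{(r-1)}\to M\to L_r$. The fiber of $o_r$ is $G\times_{P_rG}P_rF=F^{(r)}$.

(2) The projection $F^{(r)}\to P_rF$ is a base change of $G\to P_rG$. By (0.5),(a), both this projection and the composite $F\to F^{(r)}\to P_rF$ are agreements to order $r$. If $v$ and $v\circ u$ are $k$-connected maps, then $u$ is $(k-1)$-connected. Hence the assertion.

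\sss{1.4}{\bf Theorem.}\quad{\it Let $f:X\to Y$ be a map of finite complexes with $Y$ connected, and let $\ell\ge\ell(f)$. Let $\eta:F\to G$ be a map of admissible functors such that $P_\ell F\to P_\ell G$ is an equivalence. Then
$$\eta:F_f(A,B)\to G_f(A,B)$$
is bijective for all finite complexes $A$ and $B$.}

\Pf We may replace $f$ by a smash power. So by (0.3.1) we may assume that $\delta_rf$ is stably null for all $r>\ell$.

We first prove surjectivity. A class at the $n$-th stage of the colimit is a class at the initial stage for the pair $(A\sm X^{\sm n},B\sm Y^{\sm n})$. It is thus enough to show, for $\beta\in[A,G(B)]$, that some $\beta\cdot f^n$ lifts to $F$. We claim:
\smallskip

$(*)$\quad For each $r\ge\ell$, the class $\beta\cdot f^n$ lifts to $F^{(r)}(B\sm Y^{\sm n})$ for all sufficiently large $n$.
\smallskip

\noindent By (1.1),(i), a lifting for one value of $n$ gives liftings for all larger values. For $r=\ell$ the claim holds because $F^{(\ell)}\to G$ is an equivalence. Let $r>\ell$, and let $\gamma$ be a lifting of $\beta\cdot f^n$ to $F^{(r-1)}$. By (1.2) there is an integer $m$ such that
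$$o_r(\gamma\cdot f^m)=(o_r\gamma)\cdot f^m$$
is null. By (1.3.1),(1), the class $\gamma\cdot f^m$ lifts to $F^{(r)}$. This gives a lifting of $\beta\cdot f^{n+m}$, and proves $(*)$.

Now fix $r\ge\max(\ell,\dim X)$ such that $F$ and $G$ are stably $r$-excisive. The space $B\sm Y^{\sm n}$ is $(n-1)$-connected. By (1.3.1),(2), there is a constant $q$ such that
$$F(B\sm Y^{\sm n})\to F^{(r)}(B\sm Y^{\sm n})$$
is $((r+1)n-q)$-connected for large $n$. On the other hand, for large $n$,
$$\dim(A\sm X^{\sm n})\le\dim A+rn\le(r+1)n-q.$$
So the lifting given by $(*)$ lifts further to $F$. This proves surjectivity.

For injectivity, we may assume given $\alpha,\alpha'\in[A,F(B)]$ with $\eta\alpha=\eta\alpha'$. A choice of homotopy defines a class $\gamma\in[A,(F\times_GF)(B)]$ with projections $\alpha$ and $\alpha'$. The functor $F\times_GF$ is admissible. The diagonal $F\to F\times_GF$ induces an equivalence on $P_\ell$, since $P_\ell$ commutes with fiber products. Applying surjectivity to the diagonal, we see that some $\gamma\cdot f^n$ comes from $F$. Its two projections are then equal, that is, $\alpha\cdot f^n=\alpha'\cdot f^n$.

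\section{The category of smash powers.}

\sss{2.1}{\bf Lemma.}\quad{\it For $\ell\ge0$ the functors $Z\mapsto W_\ell(Z)$ and $Z\mapsto Z^{\ell+1}$ are admissible. The inclusion of the first in the second induces an equivalence on $P_\ell$.}

\Pf Let $F$ be either functor. Let $\mathcal Z$ be a strongly cocartesian cube, indexed by the subsets of a set $S$ with $r+1$ elements, whose initial maps are $k_s$-connected with $k_s\ge1$. Up to equivalence we may assume the following: $\mathcal Z(\emptyset)$ is a CW complex, $\mathcal Z(\{s\})$ is a CW complex obtained from it by adding cells of dimension at least $k_s+1$, and $\mathcal Z(T)$ is the union of the $\mathcal Z(\{s\})$, $s\in T$, along $\mathcal Z(\emptyset)$.

The space $F\mathcal Z(S)$ is a subcomplex of $\mathcal Z(S)^{\ell+1}$. Define the {\it support} of a product cell to be the set of those $s$ for which one of its factors lies in $\mathcal Z(\{s\})-\mathcal Z(\emptyset)$. Then $F\mathcal Z(T)$ consists of the cells of $F\mathcal Z(S)$ with support contained in $T$. In particular
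$$F\mathcal Z(T)\cap F\mathcal Z(T')=F\mathcal Z(T\cap T').$$
So the homotopy colimit of the $F\mathcal Z(T')$ over the proper subsets $T'$ of $T$ is their union. The other cells of $F\mathcal Z(T)$ have support equal to $T$, hence have dimension at least $\sum_{s\in T}(k_s+1)$. Thus the face of $F\mathcal Z$ indexed by the subsets of $T$ is $k(T)$-cocartesian, with
$$k(T)=\sum_{s\in T}(k_s+1)-1.$$
For a partition of $S$ into $m$ subsets $T_i$,
$$1-|S|+\sum_ik(T_i)=\sum_{s\in S}k_s+1-m\ \ge\ \sum_{s\in S}k_s-r.$$
By (0.5),(c), the functor $F$ is stably $r$-excisive for every $r$.

If $Z$ is $(k-1)$-connected, we may assume that its cells other than the base point have dimension at least $k$. The cells of $Z^{\ell+1}$ outside $W_\ell(Z)$ then have dimension at least $(\ell+1)k$. So the inclusion is an agreement to order $\ell$, and (0.5),(b) applies.

\sss{2.2}{\bf Theorem.}\quad{\it Let $f:X\to Y$ be a map from a finite complex to a connected CW complex. The sequence $\cat(f^{\sm n})$ is non-increasing, and it is eventually equal to $\ell(f)$.}

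\Pf For the functor $G(Z)=Z^{\ell+1}$, the assembly map is
$$(b_0,\dots,b_\ell)\sm y\mapsto(b_0\sm y,\dots,b_\ell\sm y).$$
It preserves the fat wedge, and for any maps $g$, $g'$ one has
$$(\Delta g)\cdot g'=\Delta\circ(g\sm g').\eqno{(2.2.a)}$$
So if $\Delta f^{\sm n}$ lifts to the fat wedge, so does $\Delta f^{\sm(n+1)}$. By (0.2) the sequence is non-increasing.

Put $\ell=\ell(f)$. Take $Y_0$ and $g=f^{\sm N}:X^{\sm N}\to Y_0^{\sm N}$ as in (0.3.1); then $\ell(g)\le\ell$. By (2.1), Theorem (1.4) applies to $g$ and the inclusion $W_\ell\to G$. Apply it to the class
$$\Delta g\in[X^{\sm N},\,G(Y_0^{\sm N})].$$
In view of (2.2.a), we find that $\Delta g^{\sm n}$ lifts to $W_\ell(Y_0^{\sm Nn})$ for some $n$, up to pointed homotopy. Composing with the inclusion of $Y_0$ in $Y$ gives $\cat(f^{\sm Nn})\le\ell$. The opposite inequality is (0.2.a).

\sss{2.3}{\bf Corollary.}\quad{\it For $f$ as in (2.2), the following conditions are equivalent.

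(i) Some $f^{\sm n}$ is null-homotopic as a map of pointed spaces.

(ii) Some $f^{\sm n}$ is stably null.

(iii) $K_*(f)=0$ for every Morava $K$-theory $K$.}

\Pf Clearly (i) implies (ii), and (ii) implies (iii) by the K\"unneth formula. Condition (iii) says that $\ell(f)=0$. The proof of (2.2) then lifts some $f^{\sm n}$ to $W_0$, which is a point.

\sss{2.4}{\it An exponent in cup length zero.}\quad
The implication from (ii) to (i) has a direct proof, which also gives a bound.

\bigskip
{\bf Proposition.}\quad{\it Let $f:X\to Y$ be stably null, with $\dim X\le d$ and $Y$ a $(c-1)$-connected space, $c\ge1$. Then $f^{\sm n}$ is null-homotopic whenever $n\ge2$ and $nd\le 2^n(nc-1)$.}

\Pf Let $\Phi(Z)$ be the fiber of $Z\to\Omega^\infty\Sigma^\infty Z$. If $Z$ is $k$-connected, $k\ge1$, then $\Phi(Z)$ is $2k$-connected by the Freudenthal theorem. A stably null map to $Z$ lifts to $\Phi(Z)$.

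It follows that a composite $Z_0\to\cdots\to Z_n$ of $n$ stably null maps lifts to $\Phi^n(Z_n)$. Indeed, lift the last map to $\Phi(Z_n)$; the composite $Z_{n-2}\to Z_{n-1}\to\Phi(Z_n)$ is stably null, and one proceeds by induction. Now $f^{\sm n}$ is the composite of $n$ maps of the form $\id\sm f\sm\id$. So it lifts to $\Phi^n(Y^{\sm n})$, which is $2^n(nc-1)$-connected, while its source has dimension at most $nd$.

\sss{2.5}{\bf Corollary.}\quad{\it For a connected finite complex $X$, the following conditions are equivalent.

(i) Some smash power of $X$ is homotopy equivalent to a suspension.

(ii) For each $k$, all sufficiently high smash powers of $X$ are homotopy equivalent to $k$-fold suspensions.

(iii) For every Morava $K$-theory $K$, the product of any two elements of the reduced cohomology $K^*(X)$ is zero.}

\Pf Condition (iii) says that $\ell(X)\le1$. So (i) implies (iii) by (0.2.a), and clearly (ii) implies (i). Assume (iii). By (2.2), some $X^{\sm n}$ with $n\ge2$ has category at most one; it is a simply connected co-$H$-space. By a theorem of B. Gray [Gr], the smash product of two simply connected co-$H$-spaces is homotopy equivalent to a suspension. So $X^{\sm2n}$ is a suspension, and $X^{\sm m}$ is a $k$-fold suspension for $m\ge2nk$.

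\section{Stabilization with respect to a finite complex.}

\sss{3.1}{\bf Theorem.}\quad{\it Let $X$ be a connected finite complex and $m\ge1$. The map
$$\colim_n\,[A\sm X^{\sm n},\,B\sm X^{\sm n}]\to\colim_n\,[A\sm X^{\sm n},\,P_m(B\sm X^{\sm n})]\eqno{(3.1.a)}$$
is bijective for all finite complexes $A$, $B$ if $m\ge\ell(X)$. If $m<\ell(X)$, it is not injective when $A=S^{m+2}$ and $B$ is the wedge of $m+1$ copies of $S^2$.}

\Pf The identity functor is admissible by the case $\ell=0$ of (2.1), and $P_m$ is admissible by (0.5). The first statement is thus (1.4) for $f=\id_X$ and the map $\id\to P_m$.

Assume $t:=m+1\le\ell(X)$. Choose a basic product in $t$ letters in which each letter occurs exactly once. For a space $Z$, the space $B\sm Z$ is the wedge of $t$ copies of $\Sigma(S^1\sm Z)$. The chosen product defines an iterated Whitehead product
$$w_Z:\Sigma\bigl((S^1\sm Z)^{\sm t}\bigr)\to B\sm Z,$$
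which is a map of functors of $Z$. By the Hilton--Milnor theorem ([Wh], Chapter XI), $\Omega w_Z$ is the inclusion of a factor in a product decomposition of $\Omega(B\sm Z)$, so it has a left homotopy inverse. Let $w=w_{S^0}:S^{t+1}\to B$.

We claim that, up to a permutation of factors,
$$w\sm\id_Z\simeq w_Z\circ\Sigma^{t+1}\delta_t\,.\eqno{(3.1.b)}$$
The adjoint of $w$ is an iterated Samelson product of the $t$ inclusions $S^1\to\Omega B$. The natural map $\Omega B\to\Map(Z,\Omega(B\sm Z))$ is a loop map, so it preserves Samelson products. In the target, commutators are formed pointwise, all the factors being evaluated at the same point of $Z$. This is the identity (3.1.b).

Take $Z=X^{\sm n}$ with $n\ge1$. Since $\ell(Z)\ge t$, the map $\Sigma^{t+1}\delta_t$ is not null. Its source is a suspension and $\Omega w_Z$ has a left inverse, so $w\sm\id_Z$ is not null. Thus $w$ gives a non-trivial element in the source of (3.1.a).

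On the other hand, the functor $Z\mapsto P_m(B\sm Z)$ is $m$-excisive. The functor $E(Z)=\Sigma((S^1\sm Z)^{\sm t})$ has $P_mE\simeq*$, because $E\to*$ is an agreement to order $m$. The composite
$$E(Z)\xrightarrow{\ w_Z\ }B\sm Z\to P_m(B\sm Z)$$
factors through $P_mE(Z)$, and is therefore null. By (3.1.b), the image of $w$ in the target of (3.1.a) is trivial.

\sss{3.2}{\bf Example.}\quad
Let $X$ be a finite complex whose cells, apart from the base point, all have odd dimension. Each $K^*(X)$ is concentrated in odd degrees, so products vanish. By (2.5), the high smash powers of $X$ are suspensions. This applies to $S^3\cup e^7$, with the cell attached by a generator of $\pi_6(S^3)$. That complex itself has category two, since the attaching map has non-zero Hopf invariant (see [BH]).

\sss{3.3}{\bf Example.}\quad
Fix a prime $p$ and a height $1\le h<\infty$. We construct a finite complex $X$ which has a non-zero product in $K(h)$ at $p$, and in no other Morava $K$-theory.

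By the periodicity theorem ([HS], Theorem 9), there are a connected finite complex $V$, whose reduced integral homology is a finite $p$-group, and a map $v:\Sigma^dV\to V$ with $d>0$, with the following property. The map $K(h)_*v$ is an isomorphism of non-zero groups, and $K(i)_*v=0$ for $0\le i<\infty$, $i\neq h$. Replacing $v$ by an iterate we may assume $d>\dim V$. Then $v$ is zero in every Morava $K$-theory except $K(h)$ at $p$.

Put $U=\Sigma V\vee S^2$ and $A=\Sigma(\Sigma^dV\sm S^1)$. Let $X$ be the mapping cone of
$$A\xrightarrow{\ \Sigma(v\sm\id)\ }\Sigma(V\sm S^1)\longrightarrow U,$$
where the second map is the Whitehead product. The mapping cone of the latter is $\Sigma V\times S^2$. So there is a map $u:X\to\Sigma V\times S^2$ which is the identity on $U$, and which induces a suspension of $v$ on the quotients by $U$. It is an isomorphism in $K(h)$. Hence $K(h)^*(X)$ has a non-zero product.

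Let $K$ be any other Morava $K$-theory, and $q:X\to\Sigma A$ the quotient map. Since $K^*(\Sigma V\times S^2)\to K^*(U)$ is surjective, $K^*(X)$ is spanned by the images of $u^*$ and $q^*$. The map $(\id\sm q)\delta_2$ factors through the contractible space $CA\sm\Sigma A$, where $CA$ is the cone. The same holds with the factors exchanged, so products with a class in the image of $q^*$ vanish. The reduced diagonal of $\Sigma V\times S^2$ is null on $U$, so it factors through the quotient by $U$. Thus $\delta_2u$ factors through a suspension of $v$, and products of two classes in the image of $u^*$ vanish as well.

Being the mapping cone of a map to a suspension, $X$ has category at most two. Therefore $\cat(X^{\sm n})=2$ for all $n$, and $K(h)$ at $p$ is the only Morava $K$-theory whose products detect this.

\sss{3.4}{\bf Example.}\quad
Let $M_j=S^2\cup_{p^j}e^3$, regarded as a suspension, and let $f_j$ be $p$ times its identity map. Then $f_j$ is zero in every Morava $K$-theory. But $f_j^{\sm n}$ is multiplication by $p^n$ on $H_{2n}(M_j^{\sm n};\mathbb Z)=\mathbb Z/p^j$, so it is not null for $n<j$. Thus the exponent in (2.2) has no bound in terms of the dimension and the number of cells. The wedge of all the $f_j$ is zero in every Morava $K$-theory and has no null smash power. So the finiteness of $X$ in (2.2) cannot be weakened to finite dimensionality.

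\bigskip\bigskip
{\bf References.}
\smallskip

[Be] Behrens, M.: The Goodwillie tower and the EHP sequence, Mem. Amer. Math. Soc. 218 (2012), no. 1026.

[BG] Berstein, I. and Ganea, T.: The category of a map and of a cohomology class, Fund. Math. 50 (1962), 265--279.

[BH] Berstein, I. and Hilton, P. J.: Category and generalized Hopf invariants, Illinois J. Math. 4 (1960), 437--451.

[DHS] Devinatz, E. S., Hopkins, M. J. and Smith, J. H.: Nilpotence and stable homotopy theory I, Ann. of Math. 128 (1988), 207--241.

[El] Eldred, R.: Goodwillie calculus via adjunction and LS cocategory, Homology Homotopy Appl. 18 (2016), 31--58.

[Go-1] Goodwillie, T. G.: Calculus II: Analytic functors, $K$-Theory 5 (1992), 295--332.

[Go-2] --- : Calculus III: Taylor series, Geom. Topol. 7 (2003), 645--711.

[Gr] Gray, B.: On generalized Whitehead products, Trans. Amer. Math. Soc. 363 (2011), 6143--6158.

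[Ho] Hopkins, M. J.: Nilpotence and finite $H$-spaces, Israel J. Math. 66 (1989), 238--246.

[HS] Hopkins, M. J. and Smith, J. H.: Nilpotence and stable homotopy theory II, Ann. of Math. 148 (1998), 1--49.

[Iw] Iwase, N.: Ganea's conjecture on Lusternik--Schnirelmann category, Bull. London Math. Soc. 30 (1998), 623--634.

[Lu] Lurie, J.: Higher Algebra, 2017.

[Ra] Rao, V. K.: Spin$(n)$ is not homotopy nilpotent for $n\ge7$, Topology 32 (1993), 239--249.

[Wh] Whitehead, G. W.: Elements of Homotopy Theory, Graduate Texts in Mathematics 61, Springer-Verlag, New York, 1978.

\end{document}
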